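\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pbl}{Open Problem}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pro}[1]{\mathbf{Pr}\left[\,#1\,\right]}
\newcommand{\Ex}[1]{\mathbf{E}\left[\,#1\,\right]}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}[1]{\overline{#1}}

\title{The Stabilisation Time of Activated Random Walks on the Torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study activated random walk, a relative of internal diffusion limited aggregation (IDLA) in which a settled particle wakes up when another particle lands on it. On the $d$-dimensional torus of side $n$, the number of jumps made before every particle is asleep has been predicted to change from linear to exponential in the volume exactly at the critical density $\rho_c$ of the model on $\Z^d$. A sharp transition was known only for $d=1$. We prove the prediction for every $d\geq2$ and every sleep rate. Below $\rho_c$, uniformly placed particles make $O(n^d)$ jumps. Above $\rho_c$, every configuration of active particles makes $e^{\Theta(n^d)}$ jumps.

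We use a coupling, resembling the Cut \& Paste coupling of Rivera, Sauerwald, Stauffer and Sylvester for IDLA, to attach the trajectories of one particle system to the ends of those of another. It also shows that above $\rho_c$ the law of the final configuration depends only on the number of particles, up to an exponentially small error. Together these results prove three conjectures of Levine and Silvestri.
\end{abstract}

\section{Introduction}

In \emph{activated random walk} (ARW) each particle is either active or asleep. An active particle performs a simple random walk at rate $1$ and, when it is alone at a site, falls asleep at rate $\lambda\in(0,\infty)$. A sleeping particle stays where it is until another particle arrives and wakes it. In the limit $\lambda\to\infty$ a particle settles at the first vacant site it finds, and we recover internal diffusion limited aggregation (IDLA).

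On $\Z^d$ the model has a critical density $\rho_c=\rho_c(d,\lambda)\in(0,1)$. Start with an independent Poisson number of active particles, of mean $\rho$, at each site. Then almost surely each site is visited finitely often if $\rho<\rho_c$, and infinitely often if $\rho>\rho_c$; see \cite{RS,RSZ,Rolla,AFG}.

Physicists usually study the conservative, or \emph{fixed-energy}, model on the torus $\T_n=(\Z/n\Z)^d$ instead \cite{DMVZ}. There any system of at most $n^d$ particles eventually falls asleep, so the two phases can only be told apart by how long this takes. Let $W(\sigma)$ be the total number of jumps made from a configuration $\sigma$ of active particles. At low density one expects a bounded number of jumps per particle. At high density one expects the activity to last until a fluctuation of exponentially small probability extinguishes it everywhere at once.

The question we address is whether these two regimes meet, and whether they meet at $\rho_c$. The difficulty is that the hypothesis $\rho>\rho_c$ carries no quantitative information. It says that the number of visits to the origin diverges with the size of the system, but the divergence could be arbitrarily slow. From this alone one has to extract an estimate that is exponential in the volume.

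\subsection{Our Contributions}

Fix $d\geq2$ and $\lambda\in(0,\infty)$. Write $|\sigma|$ for the number of particles in $\sigma$. Our main result is that the transition is sharp and takes place at $\rho_c$.

\begin{theorem}[see Theorems \ref{slow} and \ref{fast}]\label{main}
\leavevmode
\begin{enumerate}[(i)]
\item For every $\rho>\rho_c$ there are $c,C>0$ such that, for all large $n$ and every configuration $\sigma$ of active particles on $\T_n$ with $\rho n^d\leq|\sigma|\leq n^d$,
\[\Pro{e^{cn^d}\leq W(\sigma)\leq e^{Cn^d}}\geq1-e^{-cn^d}.\]
\item For every $\rho<\rho_c$ there is $C>0$ such that, if $\sigma$ consists of at most $\rho n^d$ active particles placed independently and uniformly on $\T_n$, then $W(\sigma)\leq Cn^d$ with probability $1-o(1)$.
\end{enumerate}
\end{theorem}

Until the system is asleep its total jump rate lies between $1$ and $n^d$, so in (i) the continuous stabilisation time is also $e^{\Theta(n^d)}$. Table \ref{tbl} compares part (i) with earlier results.

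\begin{table}[ht]
\centering\small
\begin{tabular}{|l|c|l|}
\hline
Reference & Dimension & Exponential time proved for\\ \hline\hline
Basu, Ganguly, Hoffman, Richey \cite{BGHR} & $d=1$ & small $\lambda$, given $\rho$\\ \hline
Forien, Gaudilli\`ere \cite{FG} & $d\geq1$ & small $\lambda$, given $\rho$\\ \hline
Asselah, Forien, Gaudilli\`ere \cite{AFG} & $d\geq1$ & all $\lambda$, large enough $\rho<1$\\ \hline
Hoffman, Johnson, Junge \cite{HJJ} & $d=1$ & all $\lambda$, all $\rho>\rho_c$\\ \hline
This paper & $d\geq2$ & all $\lambda$, all $\rho>\rho_c$\\ \hline
\end{tabular}
\caption{The slow phase of ARW on the torus.}\label{tbl}
\end{table}

Our second result is that a supercritical system forgets where its particles started. Let $\tau^\sigma$ be the final configuration of sleeping particles.

\begin{theorem}[see Theorem \ref{forget}]\label{main2}
For every $\rho>\rho_c$ there is $c>0$ such that, for all large $n$ and all active configurations with $\rho n^d\leq|\sigma|=|\sigma'|\leq n^d$, the laws of $\tau^\sigma$ and $\tau^{\sigma'}$ are within total variation distance $e^{-cn^d}$.
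\end{theorem}

This proves Conjecture 24 of Levine and Silvestri \cite{LS}. As they observe, their Conjecture 23 and the supercritical half of their Conjecture 25 follow from it. In particular the \emph{wake chain}, which repeatedly wakes all particles and stabilises them, mixes in a single step above $\rho_c$.

They also consider adding particles one at a time at uniform sites of $\T_n$, stabilising after each. Let $U_k$ be the number of jumps caused by particle $k+1$.

\begin{theorem}[see Corollary \ref{avalanche}]\label{main3}
Suppose that $f(x)/x\to\infty$ and $\log f(x)=o(x)$. Then
\[n^{-d}\min\{k:U_k\geq f(n^d)\}\to\rho_c\qquad\text{in probability.}\]
Moreover, let $k=\lfloor\rho n^d\rfloor$. If $\rho<\rho_c$ then $U_k=O(n^d)$ with probability $1-o(1)$. If $\rho_c<\rho<1$ then $\Ex{U_k}=e^{\Theta(n^d)}$.
\end{theorem}

This proves Conjecture 21 of \cite{LS} and answers Question 22 there. The last estimate cannot hold with high probability, because the new particle may land on a vacant site and fall asleep immediately.

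\subsection{Techniques Used}

Rivera, Sauerwald, Stauffer and Sylvester \cite{RSSS} compare sequential and parallel IDLA by cutting a trajectory at a site and pasting the remainder onto a trajectory that ends at that site. This changes which particle makes each step without changing the probability of the steps. We use a similar operation between two different systems. An IDLA process first carries the particles of a configuration $\sigma$ to the positions of a configuration $\xi$. We then paste a whole stabilisation of $\xi$ onto the ends of these trajectories.

This lets us reuse a single fast-stabilising configuration at any place and at any stage of another process. We deduce a finite-size criterion (Theorem \ref{criterion}): above $\rho_c$, any evenly spread configuration in a box of side $r$ needs order $r^2$ jumps from some site, with probability at least $1/2$.

The rest of the proof of Theorem \ref{main}(i) turns this probability $1/2$ into $1-e^{-cn^d}$. Disjoint blocks use independent randomness, but the part of that randomness used last depends on the whole system. We therefore need a union bound over where each block has got to, and we take three in succession. A Fourier argument bounds the probability that a box retains too many particles by a stretched exponential. An iteration then improves the bound beyond surface order. Finally, a spanning tree argument shows that the jump counts on the walls between blocks cost only surface-order entropy, even when they are exponentially large.

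\subsection{Related Work}

Rolla \cite{Rolla} and Levine and Silvestri \cite{LS} survey ARW. The lack of a sharp result on the torus is also pointed out in \cite{Forien,HJJ}. The closest earlier work is that of Hoffman, Johnson and Junge \cite{HJJ}, who show that on the cycle the stabilisation time is polynomial below $\rho_c$ and exponential above it. Their method is one-dimensional, as are the later results on cutoff \cite{HJJM} and on the stationary state \cite{JJM}. In higher dimensions \cite{FG,AFG} prove slow stabilisation in a range of parameters and deduce upper bounds on $\rho_c$. We prove the converse implication, from activity on $\Z^d$ to slow stabilisation.

Several of our tools come from elsewhere. Stacks of instructions are due to Diaconis and Fulton \cite{DF}. The least action principle for ARW is from \cite{RS}, and we use it in a form close to that of \cite{HJJ}. Green function martingales for IDLA go back to \cite{LBG}, and running IDLA as the first stage of ARW is due to Levine and Liang \cite{LL}. Comparison with paraboloids, and the patching of local supersolutions, are familiar from stochastic homogenisation \cite{CSW} and interface pinning \cite{DDS}. The uniqueness argument in Lemma \ref{count} adapts the acyclicity criterion of Friedrich and Levine \cite{FL}, which is related to Wilson's cycle popping \cite{Wilson}. The waiting particle in Corollary \ref{avalanche} is similar to couplings in \cite{LL,HJJM}.

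\section{Preliminaries}\label{prelim}

For a set $B$ of sites, $\partial B$ is its outer vertex boundary and $\ov B=B\cup\partial B$. Let $Q_r=\{x\in\Z^d:\|x\|_\infty<r\}$ for integer $r$, and let $|x|$ be the Euclidean norm. A \emph{box} is a product of intervals. Positive constants $c,C$ may change from line to line. We write w.h.p.\ for ``with probability $1-o(1)$''.

\paragraph{Stacks.}
Each site $x$ carries uniformly random neighbours $I_x(1),I_x(2),\dots$ and Bernoulli variables $\chi_x(0),\chi_x(1),\dots$ of mean $p=\lambda/(1+\lambda)$, all independent. An \emph{odometer} is a finitely supported function $u$ from the sites to the non-negative integers. Put
\[Lu(x)=\sum_{y\sim x}\#\{k\leq u(y):I_y(k)=x\}-u(x),\qquad \Delta u(x)=\frac1{2d}\sum_{y\sim x}u(y)-u(x).\]
Note that $\Delta|x|^2=1$. A \emph{configuration} is an integer-valued function $\sigma$. Negative values are allowed, and $\sigma\geq0$ represents active particles. The \emph{height} of $x$ under $u$ is $\sigma(x)+Lu(x)$. To \emph{topple} $x$ is to increase $u(x)$ by one. Any site may be toppled, but the toppling is \emph{legal} only if the height of $x$ exceeds $\chi_x(u(x))$.

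Legal topplings give the usual site-wise representation of ARW \cite{RS,Rolla} with only the jumps counted: $\chi_x(k)$ records whether there is a sleep instruction between jump instructions $k$ and $k+1$ at $x$.

Call $u$ a \emph{barrier} for $\sigma$ on $B$ if $\sigma(x)+Lu(x)\leq\chi_x(u(x))$ for all $x\in B$.

\begin{lem}[Least action]\label{least}
Let $u$ be a barrier for $\sigma$ on $B$. Suppose that a sequence of topplings leads from the odometer $v_0$ to $v$, and that those in $B$ are legal. If $v_0\leq u$ on $B$ and $v\leq u$ on $\partial B$, then $v\leq u$ on $B$.
\end{lem}
\begin{proof}
Consider the first toppling which takes some $x\in B$ above $u(x)$. Just before it the odometer equals $u$ at $x$ and is at most $u$ on $\ov B$. So the height of $x$ is at most $\chi_x(u(x))$, and the toppling is not legal.
\end{proof}

Let $V$ be a finite subset of $\Z^d$, or let $V=\T_n$ with $\sigma\geq0$ and $|\sigma|\leq n^d$. Legal topplings in $V$ almost surely come to an end. By Lemma \ref{least} the resulting odometer $m_V^\sigma$ does not depend on their order and is increasing in $\sigma$. Write $\tau_V^\sigma$ for the restriction of $\sigma+Lm_V^\sigma$ to $V$. It takes values in $\{0,1\}$ if $\sigma\geq0$. We drop indices when they are clear. On the torus, $W(\sigma)$ has the law of $\sum_xm(x)$.

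We use two facts about $\rho_c$. First, $\rho_c<1$ \cite{AFG}. Second, let $\sigma$ be \emph{Poisson$(\rho)$}, meaning i.i.d.\ Poisson of mean $\rho$, on $\Z^d$. Then $\sup_Vm_V^\sigma(0)$ is almost surely finite if $\rho<\rho_c$ and almost surely infinite if $\rho>\rho_c$ \cite{RS,Rolla}.

\paragraph{Random walk estimates.}
Functions on $Q_n$ are extended by zero. Let $P_t=e^{t\Delta}$ be the semigroup of the walk killed on leaving $Q_n$, and put $G_t=\int_0^tP_s\,ds$ and $G=G_\infty$. These operators are symmetric, $-\Delta Gf=f$ on $Q_n$, and $G=G_t+P_tG$. Let $\|f\|^2=n^{-d}\sum_xf(x)^2$. In this norm $-\Delta$ has an orthonormal basis of eigenfunctions $e_j$, $j\in\{1,\dots,2n-1\}^d$. They are products of sines with $|e_j|\leq1$, and their eigenvalues $\mu_j$ are of order $|j|^2/n^2$.

\begin{lem}\label{heat}
Let $f$ be a function on $Q_n$. The following hold with $C=C(d)$.
\begin{enumerate}[(i)]
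\item If $|f|\leq1$, then across any edge $P_tf$, $G_tf$ and $Gf$ change by at most $Ct^{-1/2}$, $Ct^{1/2}$ and $Cn$ respectively. Also $|Gf|\leq dn^2$.
\item If $1\leq t\leq r^2$, then $\sum_{z\in2r\Z^d}\max_{z+\ov Q_r}(P_tf)^2\leq Ct^{-d/2}n^d\|f\|^2$.
\end{enumerate}
\end{lem}

An \emph{exploration} is a sequence of topplings, starting from the zero odometer, that is chosen without looking at any $I_x(k)$ before it is used. For a finitely supported $f$ define
\[M_f(u)=\sum_xf(x)(Lu-\Delta u)(x),\qquad D_f(y)=\max_{y'\sim y}(f(y')-f(y))^2.\]
Let $E_u=G(Lu-\Delta u)$, so that $Lu=\Delta(u-E_u)$ on $Q_n$.

\begin{lem}\label{conc}
The following hold for all $n\geq n_0(d)$.
\begin{enumerate}[(i)]
\item The probability that a given exploration passes through an odometer $u$ with $|M_f(u)|\geq s$ and $\sum D_fu\leq v$ is at most $2e^{-s^2/(2v)}$.
\item With probability at least $1-e^{-n^{1/3}}$, every odometer $u\leq3dn^2$ in a given exploration satisfies $\|E_u\|_\infty\leq n^{7/4}$.
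\item If $\sigma$ is Poisson$(\rho)$ with $\rho\leq2$, then $\|G(\sigma-\rho)\|_\infty\leq n^{7/4}$ with probability at least $1-e^{-n^{1/3}}$.
\item If $\sigma\in\{0,1\}^{Q_n}$ and $D:Q_n\to[0,A]$, then $\Pro{\sum Dm_{Q_n}^\sigma>2dn^2(\sum D+As)}\leq e^{-s}$.
\end{enumerate}
\end{lem}

Suppose that $\sigma\geq0$ and $G\sigma\leq2dn^2$. Legal topplings in $Q_n$ keep the heights non-negative, so $u-E_u=G(-Lu)\leq G\sigma$ throughout. On the event in (ii) the odometer therefore never reaches $3dn^2$. So with probability at least $1-e^{-n^{1/3}}$,
\begin{equation}\label{green}
\|m_{Q_n}^\sigma-G(\sigma-\tau_{Q_n}^\sigma)\|_\infty\leq n^{7/4}.
\end{equation}

\paragraph{Road Map.}
Section \ref{coupling} introduces the coupling and proves the finite-size criterion. Section \ref{boxes} bounds the probability that a box retains too many particles. Section \ref{torus} proves the results on the torus, and Section \ref{conclusion} lists some open problems. Lemmas \ref{heat} and \ref{conc} are routine and are proved in Appendix \ref{app}.

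\section{Coupling and a Finite-Size Criterion}\label{coupling}

A configuration $\xi$ on $Q_r$ is \emph{$(\rho,\eta)$-dense} if $\xi\geq\rho+\Delta g$ on $Q_r$ for some real function $g$ on $\ov Q_r$ with $\max g-\min g\leq\eta r^2$. It is a \emph{$(\rho,\eta)$-template at scale $r$} if in addition
\[\Pro{\max m_{Q_r}^\xi\leq\eta r^2}\geq1/2.\]
For templates we always require that $0<\rho\leq2$, that $\eta\geq r^{-1/4}$, and that $r$ exceeds a large constant depending on $d$. In this section we prove the following.

\begin{thm}\label{criterion}
There is $C_0=C_0(d)$ such that, if a $(\rho,\eta)$-template exists at some scale, then $\rho_c\geq\rho-C_0\eta$.
\end{thm}

\subsection{Cutting and Pasting}

Let $\mathcal F_u$ be generated by the $I_x(k)$ with $k\leq u(x)$, the $\chi_x(k)$ with $k<u(x)$, and the initial configuration. A random odometer $w$ is \emph{fresh} if $\{w=u\}\in\mathcal F_u$ for every $u$, and we write $\mathcal F_w$ for the associated stopped $\sigma$-field. The \emph{stacks above $w$} are $I_x(w(x)+\cdot)$ and $\chi_x(w(x)+\cdot)$.

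By \emph{IDLA towards $\xi$} in $B$ we mean toppling sites $x\in B$ of height greater than $\xi(x)$ until none is left. This looks at no variable $\chi$, so it preserves freshness. Once it has toppled a site $x$, the height of $x$ stays at least $\xi(x)$.

\begin{lem}[Cut \& Paste]\label{paste}
Let $w$ be fresh, and let $\xi$ be $\mathcal F_w$-measurable with $\sigma+Lw\leq\xi$ on $B$. Let $m'$ be the odometer that stabilises $\xi$ in $B$ using the stacks above $w$. Given $\mathcal F_w$, this stabilisation has the law of an ordinary stabilisation of $\xi$, and $w+m'$ is a barrier for $\sigma$ on $B$. If $\sigma+Lw=\xi$ on $B$, then the topplings from $w$ to $w+m'$ are legal for $\sigma$.
\end{lem}
\begin{proof}
The stacks above a fixed $u$ have the original law and are independent of $\mathcal F_u$. Summing over the values of $w$ gives the first claim. Let $L'$ be the operator $L$ for the stacks above $w$. For any odometer $v$ we have $\sigma+L(w+v)=\sigma+Lw+L'v\leq\xi+L'v$ on $B$, with equality if $\sigma+Lw=\xi$. This gives the other two claims.
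\end{proof}

IDLA towards the constant $1$ is legal. Hence for $\sigma\geq0$ the law of $\tau_B^\sigma$ is a mixture of the laws of $\tau_B^{\sigma'}$ with $\sigma'\in\{0,1\}^B$.

\subsection{Cups}

An \emph{$(\eps,\theta)$-cup} of scale $r$ at $z$ is a barrier $u$ for $\sigma$ on $z+Q_r$ such that
\[\eps|x-z|^2\leq u(x)\leq\eps|x-z|^2+\theta r^2\qquad\text{for all }x\in z+\ov Q_r.\]
Its existence depends only on $\sigma$ and the stacks in $z+\ov Q_r$. The next lemma trades a little density for curvature.

\begin{lem}\label{cup}
Suppose that a $(\rho,\eta)$-template exists at scale $r$. Let $0<\eps\leq1$, let $J\geq1$ be an integer with $10J\eta\leq1$, and let $\sigma$ be Poisson$(\rho')$ with $\rho'\leq\rho-\eps$. Then an $(\eps,10J\eta)$-cup of scale $r$ exists at $0$ with probability at least $1-2^{1-J}$.
\end{lem}
\begin{proof}
Let $\xi$ be the template, let $g$ be the function in its definition, and put $a=\eta r^2\geq r^{7/4}$. We explore in rounds $j=0,\dots,J-1$, each with three steps.
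\begin{enumerate}[(1)]
\item Topple the sites of $\ov Q_r$ until the odometer there equals $\psi_j(x)=\lceil\eps|x|^2+10ja\rceil$.
\item Run IDLA towards $\xi$ in $Q_r$. If the odometer exceeds $\psi_j+6a$ anywhere, abandon the whole exploration.
\item Paste a stabilisation of $\xi$ in $Q_r$. Stop it and go to the next round as soon as it requires more than $a$ topplings at some site.
\end{enumerate}
Round $j$ stays below $\eps|x|^2+(10j+8)a$. So step (1) of the next round is possible and ends at a fresh odometer. Also, all odometers are at most $(d+1)r^2$. By Lemma \ref{paste}, each attempt at step (3) is completed with conditional probability at least $1/2$, and a completed attempt gives the required cup.

It remains to bound the probability of abandoning. Put $s=G(\sigma-\rho')$, with $G$ taken in $Q_r$. By Lemma \ref{conc}(ii) and (iii), outside an event of probability $2e^{-r^{1/3}}$ we have $\|s\|_\infty\leq a$, and $\|E_u\|_\infty\leq a$ throughout the exploration. This probability is at most $2^{-J}$, because $J\leq r^{1/4}$.

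Let $u$ be an odometer during step (2), and let $S\subseteq Q_r$ be the set of sites toppled so far in this step. On $S$ we have
\[\rho'+\Delta(u-E_u-s)=\sigma+Lu\geq\xi\geq\rho+\Delta g.\]
Thus $u-\eps|x|^2-E_u-s-g$ is subharmonic on $S$. Its maximum over $\ov Q_r$ is therefore attained outside $S$, where $u=\psi_j$. It follows that $u\leq\eps|x|^2+10ja+1+5a$ on $\ov Q_r$, so the exploration is not abandoned.
\end{proof}

\begin{lem}\label{confine}
Let $\eps r^2\geq4$ and $\theta\leq\eps/2$. If every site of $V$ is within distance $r/2$ of the centre of an $(\eps,\theta)$-cup of scale $r$, then $m_V^\sigma\leq\eps r^2$ everywhere.
\end{lem}
\begin{proof}
Stabilise $V$ one toppling at a time. As long as the odometer is at most $\eps r^2$ everywhere, it lies below each cup on the boundary of that cup. By Lemma \ref{least} it then lies below each cup in the interior, so it is at most $3\eps r^2/4$ everywhere. One more toppling cannot take it above $\eps r^2$.
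\end{proof}

\subsection{Proof of the Criterion}

\begin{lem}\label{double}
There are integers $K$ and $J$, depending only on $d$, with the following property. If a $(\rho,\eta)$-template exists at scale $r$ and $20J\eta<\min(\rho,1)$, then a $(\rho-20J\eta,\eta/2)$-template exists at scale $Kr$.
\end{lem}
\begin{proof}
The box $Q_{Kr}$ is covered by $(CK)^d$ balls of radius $r/2$ centred at lattice sites. Choose $J=O(\log K)$ with $(CK)^d2^{1-J}\leq1/4$, and take $K\geq256$ so large that $40J\leq K^2$.

Let $\eps=20J\eta$ and let $\sigma$ be Poisson$(\rho-\eps)$. By Lemmas \ref{cup} and \ref{confine}, with probability at least $3/4$ we have $m_{Q_{Kr}}^\sigma\leq\eps r^2\leq(\eta/2)(Kr)^2$. We also have $2(Kr)^{-1/4}\leq\eta/2$. So by Lemma \ref{conc}(iii), with probability at least $9/10$ the configuration $\sigma$ is $(\rho-\eps,\eta/2)$-dense on $Q_{Kr}$, with $g=-G(\sigma-\rho+\eps)$. Both events hold with probability greater than $1/2$, so some value of $\sigma$ is a template.
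\end{proof}

\begin{pro}\label{nested}
There is $C_0=C_0(d)$ with the following property. Suppose that a $(\rho,\eta)$-template exists at scale $r$, and that $\rho'=\rho-C_0\eta>0$. Let $\sigma$ be Poisson$(\rho')$ and let $r_k=K^kr$ for $k\geq0$. Then there are numbers $\eps_k,\theta_k$ with
\[4r_k^{-2}\leq2\theta_k\leq\eps_k\leq1,\qquad\eps_{k+1}+K^2\theta_{k+1}\leq\eps_k,\]
such that an $(\eps_k,\theta_k)$-cup of scale $r_k$ exists at a given site with probability at least $1-q_k$, where $q_k=2^{1-(k+2)^2}$.
\end{pro}
\begin{proof}
Put $\theta_k=10(k+2)^22^{-k}\eta$ and $\eps_k=2K^2\sum_{j\geq k}\theta_j$. Then $\eps_0=C_1\eta$ for some $C_1=C_1(d)$. Take $C_0=2(40J+C_1)$. The stated inequalities follow from $C_0\eta<2$, $\eta\geq r^{-1/4}$ and $\theta_{k+1}\leq2\theta_k$. Iterating Lemma \ref{double} gives a $(\rho-40J\eta,2^{-k}\eta)$-template at every scale $r_k$. Since $\rho'\leq\rho-40J\eta-\eps_k$, we can apply Lemma \ref{cup} to it with $(k+2)^2$ rounds.
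\end{proof}

We call these cups \emph{$k$-cups}. Suppose that there is a $k$-cup at $z$ and that
\begin{equation}\label{rim}
m_V(x)\leq\eps_k|x-z|^2\qquad\text{for all }x\in z+\partial Q_{r_k}.
\end{equation}
By Lemma \ref{least}, $m_V$ lies below the cup. Hence $m_V(z)\leq r_k^2$. Moreover, if $k\geq1$ then \eqref{rim} holds for $k-1$, because $\eps_k+K^2\theta_k\leq\eps_{k-1}$.

\begin{proof}[Proof of Theorem \ref{criterion}]
We may assume that $\rho'=\rho-C_0\eta>0$. As $\sum_kq_k<1$, with positive probability there is a $k$-cup at $0$ for every $k$. For any finite $V$, \eqref{rim} holds with $z=0$ once $V\subseteq Q_{r_k}$. Descending through the scales gives $m_V(0)\leq r^2$. So $\sup_Vm_V(0)$ is finite with positive probability, and $\rho'\leq\rho_c$.
\end{proof}

\section{Bounds on Boxes}\label{boxes}

Call $\tau\in\{0,1\}^{Q_n}$ \emph{$\eps$-crowded} if $\sum_{x\in A}\tau(x)\geq\rho_c|A|+\eps n^d$ for some box $A\subseteq Q_n$. Let $\mathsf H(\alpha)$ be the statement that for every $\eps\in(0,1)$ and all large $n$,
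\[\sup_{\sigma\geq0}\Pro{\tau_{Q_n}^\sigma\text{ is $\eps$-crowded}}\leq\exp(-n^\alpha).\]
By the observation after Lemma \ref{paste}, it suffices to check this for $\sigma\in\{0,1\}^{Q_n}$.

\begin{thm}\label{box}
$\mathsf H(d-1/2)$ holds.
\end{thm}

What matters for the torus is that the exponent exceeds $d-1$. Put $\gamma=1/(40d)$. Theorem \ref{box} follows from the next two propositions, the second of which is applied finitely many times.

\begin{pro}\label{base}
$\mathsf H(1/12)$ holds.
\end{pro}

\begin{pro}\label{step}
If $1/12\leq\alpha\leq d-1/2$, then $\mathsf H(\alpha)$ implies $\mathsf H(\alpha+\gamma/5)$.
\end{pro}

In this section $m=m_{Q_n}^\sigma$ and $\tau=\tau_{Q_n}^\sigma$, and the operators $P_t$, $G_t$, $G$ refer to $Q_n$.

\subsection{A Stretched Exponential Bound}

We would like to guess $m$ to within $\eta r^2$ and then apply Theorem \ref{criterion} in each block of scale $r$. This gains only a constant factor per block, so the guess must cost much less than one bit per block. That is possible at a scale where $\tau$ has little Fourier mass.

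\begin{proof}[Proof of Proposition \ref{base}]
Put $\delta=2^{-d-3}\eps$ and fix $\eta\in(0,1)$ with $10C_0\eta<\delta$. Let $\Lambda$ be an integer which is large in terms of $\delta$ and $\eta$, and then let $n\to\infty$. In this proof $C$ depends only on $d$.

\emph{Step 1: choosing a scale.}
Consider the scales $r=\lfloor n^{1-1/(10d)}\rfloor\Lambda^{2i}$ for $1\leq i\leq\Lambda^8$. To each we associate the band of eigenvalues $(\Lambda^{-2}r^{-2},\Lambda^2r^{-2}]$. These bands are disjoint, and $\|\zeta\|^2\leq2^d$ for every $\zeta\in\{0,1\}^{Q_n}$. So the projection of $\zeta$ onto at least one band has norm at most $2^{d/2}\Lambda^{-4}$.

Fix one of the scales $r$. Let $\mathcal C$ be the set of $\eps$-crowded $\zeta$ whose projection onto the band of $r$ is this small. Put $N=(n/r)^d$, which is of order $n^{1/10}$, and $t=\eta r^2$, which exceeds $n^{7/4}$. It suffices to show that $\Pro{\tau\in\mathcal C}\leq2e^{-\delta N/8}$. By a \emph{block} we mean a set $z+Q_r\subseteq Q_n$ with $z\in2r\Z^d$.

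\emph{Step 2: a small net.}
Let $\Pi$ be the projection onto the eigenvalues $\mu_j\leq(\Lambda r)^{-2}$. For $\zeta\in\mathcal C$, treating the band and the eigenvalues above it separately gives $\|G(\zeta-\Pi\zeta)\|\leq Cr^2/\Lambda^2$.

The vectors $G\Pi\zeta$ lie in an ellipsoid with semi-axes $2^{d/2}/\mu_j$, all larger than $r^2/\Lambda^2$. Let $\mathcal N$ be a maximal subset of $\mathcal C$ for which these vectors are $r^2/\Lambda^2$-separated. Put $R=n/(\Lambda r)$. Comparing volumes,
\[\log|\mathcal N|\leq\sum_{\mu_j\leq(\Lambda r)^{-2}}\log\frac{C\Lambda^2}{r^2\mu_j}\leq\sum_{|j|\leq CR}\log\frac{C\Lambda^4R^2}{|j|^2}\leq CR^d\log\Lambda\leq\frac{\delta N}8.\]
By maximality, if $\tau\in\mathcal C$ then there is $\zeta\in\mathcal N$ with
\begin{equation}\label{net}
\|G(\tau-\zeta)\|\leq Cr^2/\Lambda^2.
\end{equation}

\emph{Step 3: many blocks are rich.}
Fix $\zeta\in\mathcal N$, and call a block \emph{rich} if $P_{2t}\zeta\geq\rho_c+\delta$ throughout it. We claim that at least $3\delta N$ blocks are rich.

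Let $T=\Lambda r^2$, and let $A$ be a box which shows that $\zeta$ is crowded. Since $\sqrt T=o(n)$, we have $\sum_A(P_T\zeta-\rho_c)\geq(\eps-o(1))n^d$. The blocks inside $A$ cover all but $o(n^d)$ of its sites, $P_T\zeta\leq1$, and $\eps n^d=8\delta(2n)^d$. Hence at least $4\delta N$ blocks contain a site where $P_T\zeta\geq\rho_c+3\delta$. By Lemma \ref{heat}(i), $P_T\zeta$ varies by at most $C\Lambda^{-1/2}\leq\delta$ on a block.

Next, $P_{2t}\zeta-P_T\zeta=P_tf$ with $f=(P_t-P_{T-t})\zeta$. The multiplier $e^{-t\mu}-e^{-(T-t)\mu}$ lies in $[0,1]$. It is at most $1/\Lambda$ below the band and at most $e^{-\eta\Lambda^2}$ above it. Thus $\|f\|\leq C/\Lambda$. By Lemma \ref{heat}(ii), $|P_tf|$ exceeds $\delta$ in at most $C\eta^{-d/2}\delta^{-2}\Lambda^{-2}N\leq\delta N$ blocks. This proves the claim.

\emph{Step 4: cutting at the guessed odometer.}
For $\zeta\in\mathcal N$ define
\[F=G(\sigma-\zeta),\qquad\psi=\max(0,\lceil F-3t\rceil),\qquad\xi=\sigma+L\psi.\]
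The odometer $\psi$ is deterministic and at most $dn^2$. In each block, stabilise $\xi$ using the stacks above $\psi$. Call the block \emph{busy} if some site topples more than $10t$ times, and \emph{dense} if $\xi$ is $(\rho_c+\delta,10\eta)$-dense on it. Let $\mathcal E_\zeta$ be the event that at least $2\delta N$ blocks are dense but at most $\delta N/2$ are busy.

The dense blocks are determined by $\mathcal F_\psi$. Given $\mathcal F_\psi$, the blocks are busy independently. A dense block is busy with probability greater than $1/2$, since otherwise Theorem \ref{criterion} would give $\rho_c\geq\rho_c+\delta-10C_0\eta$. By Hoeffding's inequality, $\Pro{\mathcal E_\zeta}\leq e^{-\delta N/4}$.

\emph{Step 5: the union bound.}
Outside an event of probability $(1+|\mathcal N|)e^{-n^{1/3}}$, the estimate \eqref{green} holds and $\|E_\psi\|_\infty\leq t$ for every $\zeta\in\mathcal N$. Suppose that this is so and that $\tau\in\mathcal C$, and take $\zeta$ as in \eqref{net}. We show that $\mathcal E_\zeta$ occurs. A union bound over $\mathcal N$ then finishes the proof.

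By \eqref{net} and Lemma \ref{heat}(ii), all but $C\eta^{-2-d/2}\Lambda^{-4}N\leq\delta N/2$ blocks $B$ satisfy $|P_tG(\tau-\zeta)|\leq t$ on $\ov B$. Let $B$ be such a block. Since $|G_t(\tau-\zeta)|\leq t$, the estimate \eqref{green} gives $|m-F|\leq3t$ on $\ov B$. Therefore
\[F-3t\leq\psi\leq m\leq F+3t\qquad\text{on }\ov B.\]
Now $m$ is a barrier on $B$. By Lemmas \ref{least} and \ref{paste}, the stabilisation of $\xi$ in $B$ has odometer at most $m-\psi\leq6t$. So $B$ is not busy. Furthermore, on $Q_n$ we have
\[\xi=\zeta+\Delta(\psi-F-E_\psi)=P_{2t}\zeta+\Delta(\psi-F-E_\psi-G_{2t}\zeta),\]
and the function in the last bracket varies by at most $6t+2t+2t$ on $\ov B$. So $B$ is dense if it is rich. By Step 3, at least $2\delta N$ blocks are dense.
\end{proof}

\subsection{Improving the Exponent}

We now need probabilities much smaller than the error probability in \eqref{green}. So we allow a sparse set of sites at which $m$ is irregular.

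\begin{lem}\label{approx}
Let $1/12\leq\alpha\leq d-1/2$, $h=n^{2-2\gamma}$ and $\sigma\in\{0,1\}^{Q_n}$. There is a deterministic family $\Psi$ of odometers with $\log|\Psi|\leq Cn^\alpha\log n$ such that, with probability at least $1-\exp(-cn^{\alpha+\gamma})$,
\[\sum_xm(x)\leq Cn^{d+2}\qquad\text{and}\qquad\psi\leq m\leq\psi+4h\ \text{ for some }\psi\in\Psi.\]
\end{lem}
\begin{proof}
The first bound fails with probability at most $e^{-n^d}$, by Lemma \ref{conc}(iv). Put $t=n^{2-6\gamma}$ and $k=\lceil n^\alpha\rceil$. We have
\[m-P_tm=-G_t\Delta m=G_t(\sigma-\tau)+G_t(Lm-\Delta m).\]
The first term on the right is at most $t$ in absolute value. Call a site \emph{exceptional} if the second exceeds $h$ in absolute value there.

Suppose that there are at least $k$ exceptional sites. By the symmetry of $G_t$, we then have $M_f(m)\geq kh$ for some $f=G_tb$, where $b:Q_n\to\{0,\pm1\}$ has exactly $k$ non-zero values. Fix such a $b$. Lemma \ref{heat}(i) gives $D_f\leq Ct$. Since $(1-e^{-t\mu})^2/\mu\leq t$, we also have
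\[\sum D_f\leq4d\sum f\cdot(-\Delta f)\leq4dtk.\]
By Lemma \ref{conc}(iv), $\sum D_fm\leq Cn^{2+\gamma}tk$ outside an event of probability $\exp(-kn^\gamma)$. As $h^2=tn^{2+2\gamma}$, Lemma \ref{conc}(i) now gives $\Pro{M_f(m)\geq kh}\leq3\exp(-ckn^\gamma)$. There are at most $\exp(Ck\log n)$ choices of $b$. So with the required probability there are fewer than $k$ exceptional sites.

It remains to describe $m$ cheaply. Its coefficients in the basis $(e_j)$ are at most $Cn^2$ in absolute value. In the expansion of $P_tm$, discard the terms with $|j|>n^{3\gamma}\log n$ and round the other coefficients to the nearest multiple of $(2n)^{-d}$. The result $F$ satisfies $|F-P_tm|\leq1$. It has at most $\exp(Cn^{3\gamma d}\log^{d+1}n)$ possible values, and $3\gamma d<\alpha$.

Let $\psi=m$ at the exceptional sites. Elsewhere $|m-F|\leq t+h+1\leq2h$, and we let $\psi=\max(0,\lceil F-2h\rceil)$. The exceptional sites and their values can be chosen in at most $\exp(Ck\log n)$ ways.
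\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
Fix $\eps$ and $\sigma\in\{0,1\}^{Q_n}$, and put $r=\lfloor n^{1-\gamma/2}\rfloor$. Let $\varphi(x)=\prod_i\cos(\pi x_i/2r)$ on $Q_r$, and $\varphi=0$ elsewhere. This function is superharmonic on $Q_r$ and changes by at most $C/r$ across an edge. Writing each factor as an integral of its level sets shows that $\varphi$ is an average of indicators of boxes. Thus
\begin{equation}\label{layer}
\sum\varphi\cdot(\zeta-\rho_c)\leq\eps'r^d\qquad\text{whenever }\zeta\in\{0,1\}^{Q_r}\text{ is not $\eps'$-crowded}.
\end{equation}

Given a box $A\subseteq Q_n$ and $z\in\{0,\dots,2r-1\}^d$, consider the blocks $y+Q_r\subseteq A$ with $y\in z+2r\Z^d$. Let $S$ be their union, and let $\Phi$ be the sum of the corresponding translates of $\varphi$. The average of $\Phi(x)$ over $z$ equals $(2r)^{-d}\sum\varphi\geq c$ at all but $O(rn^{d-1})$ sites of $A$. So if $\tau$ is $\eps$-crowded, then for some $A$ and $z$,
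\begin{equation}\label{tested}
\sum\Phi\cdot(\tau-\rho_c)\geq5\eps'n^d,
\end{equation}
where $\eps'\in(0,1)$ depends only on $\eps$ and $d$.

Fix $A$, $z$ and $\psi\in\Psi$. We bound the probability of the event $\mathcal E$ that \eqref{tested} holds together with the conclusion of Lemma \ref{approx} for this $\psi$. Topple each $x\in\partial S$ exactly $\psi(x)$ times, and then stabilise $S$ legally. Let $u$ be the resulting odometer and $\tau'=\sigma+Lu$. On $\mathcal E$ we have $u\leq m$ by Lemma \ref{least}. Summation by parts gives
\[\sum\Phi\cdot(\tau-\tau')=\sum(m-u)\Delta\Phi+M_\Phi(m)-M_\Phi(u).\]
We have $\Delta\Phi\leq0$ on $S$, $\Delta\Phi\leq C/r$ on $\partial S$, and $\Delta\Phi=0$ elsewhere. Since $|\partial S|\leq Cn^d/r$, on $\mathcal E$ the first sum on the right is at most $Cn^dh/r^2=o(n^d)$.

On $\mathcal E$ we also have $\sum D_\Phi u\leq\sum D_\Phi m\leq Cn^{d+2}/r^2$. By Lemma \ref{conc}(i), the probability that $\mathcal E$ occurs and one of the two martingale terms exceeds $\eps'n^d$ in absolute value is at most $4\exp(-cn^{d-\gamma})$.

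On the rest of $\mathcal E$ we have $\sum\Phi\cdot(\tau'-\rho_c)\geq2\eps'n^d$. There are at most $(n/r)^d$ blocks, so by \eqref{layer} the configuration $\tau'$ is $\eps'$-crowded in at least $\eps'(n/2r)^d$ of them. No two blocks are adjacent. Given the instructions used on $\partial S$, they are therefore stabilised independently from non-negative configurations. By $\mathsf H(\alpha)$, this case has probability at most
\[2^{(n/r)^d}\exp\left(-\eps'(n/2r)^dr^\alpha\right)\leq\exp\left(-cn^{\alpha+\gamma(d-\alpha)/2}\right)\leq\exp(-cn^{\alpha+\gamma/4}).\]
There are at most $\exp(Cn^\alpha\log n)$ choices of $(A,z,\psi)$. A union bound and Lemma \ref{approx} complete the proof.
\end{proof}

\section{The Torus}\label{torus}

In this section $m$ and $\tau$ refer to the stabilisation of the whole of $\T_n$. The maximal expected hitting time $t_{hit}$ of simple random walk on $\T_n$ is at most polynomial in $n$. Suppose that $\sigma,\xi\geq0$ and $|\sigma|\leq|\xi|\leq n^d$. Then IDLA towards $\xi$ can be run by letting one surplus particle at a time walk to a site of height below $\xi$. It makes at most $n^dt_{hit}$ topplings in expectation.

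\subsection{The Slow Phase}

\begin{thm}\label{slow}
For every $\rho>\rho_c$ there are $c,C>0$ such that, for all large $n$ and all $\sigma\geq0$ with $\rho n^d\leq|\sigma|\leq n^d$,
\[\Pro{\min_xm(x)\leq e^{cn^d}}\leq e^{-cn^d}\qquad\text{and}\qquad\Ex{W(\sigma)}\leq e^{Cn^d}.\]
\end{thm}

Let $r$ be a large constant and $n\geq r^2$. Pack $\lfloor n/2r\rfloor^d$ translates of $Q_r$ into $\T_n$ along a grid of spacing $2r$. We call them blocks, and we call the set $Z$ of remaining sites the \emph{walls}. No two blocks are adjacent, and $|Z|\leq Cn^d/r$. The set $Z$ is a union of coordinate hyperplanes in all $d$ directions, so it is connected because $d\geq2$.

For an odometer $w$ on $Z$, let $v_w$ be obtained by toppling $Z$ according to $w$ and then running IDLA towards $1$ in the blocks. Let $f_w$ be the restriction of $\sigma+Lv_w$ to $Z$. Infinitely many $w$ may be able to produce a given $f_w$. The next lemma shows that few of them do so on average.

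\begin{lem}\label{count}
For every $o\in Z$, every integer $h\geq0$ and every $f:Z\to\Z$,
\[\sum_{w:\,w(o)=h}\Pro{f_w=f}\leq(2d)^{|Z|-1}.\]
\end{lem}
\begin{proof}
Fix a spanning tree of $Z$ rooted at $o$. Let $\mathcal T_w$ be the event that $I_x(w(x)+1)$ is the parent of $x$ for every $x\in Z\setminus\{o\}$. It has probability $(2d)^{1-|Z|}$ and is independent of $f_w$. So it suffices to show that the events $\{f_w=f\}\cap\mathcal T_w$ with $w(o)=h$ are disjoint.

Suppose that they occur for both $w$ and $w'$. Obtain $v$ from $v_w$, and $v'$ from $v_{w'}$, by toppling each site of $Z\setminus\{o\}$ once more. These topplings follow the tree. So the heights under $v$ and $v'$ still agree on $Z$, and the heights in the blocks are unchanged.

Let $A=\{x:v(x)>v'(x)\}$. A site of $A\setminus Z$ was toppled during the IDLA for $w$. It therefore has height exactly $1$ under $v$, and it has height at most $1$ under $v'$. Hence $\sum_ALv\geq\sum_ALv'$.

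Now $\sum_ALv$ is the number of jumps into $A$ from outside, minus the number of jumps out of $A$. As $v\leq v'$ outside $A$, the odometer $v$ makes no more jumps into $A$ than $v'$ does. So it makes no more jumps out of $A$ either. This means that $I_x(k)\in A$ whenever $x\in A$ and $v'(x)<k\leq v(x)$.

Taking $k=v(x)$, we see that the parent of each non-root site of $A\cap Z$ lies in $A$. But $o\notin A$, so $A\cap Z$ is empty. Thus $w\leq w'$, and $w=w'$ by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{slow}]
Write $\rho=\rho_c+3\eps$. Fix a site $o$ and an integer $h\geq0$, and translate the grid so that $o\in Z$. Until $r$ is fixed, constants do not depend on it.

Let $u_w$ be obtained from $v_w$ by stabilising the blocks legally. If $w$ is the restriction of $m$ to $Z$, then $u_w=m$. Indeed the two odometers agree on $Z$, both are barriers on the blocks, and both use only legal topplings there. So Lemma \ref{least} applies in both directions.

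For this $w$ we have $f_w\leq\tau\leq1$ on $Z$, because topplings in the blocks can only raise the heights on $Z$. The heights in the blocks under $v_w$ are at most $1$, so $\sum_Z(1-f_w)\leq n^d$. Let $\mathcal D$ be the set of integer functions on $Z$ with these two properties. Then
\[|\mathcal D|=\binom{n^d+|Z|}{|Z|}\leq\exp\left(Cn^d\,\frac{\log r}r\right).\]

Take $r$ so large that $|Z|\leq\eps n^d$. Then the blocks hold at least $(\rho_c+2\eps)n^d$ particles of $\tau$. A block that is not $\eps$-crowded holds at most $(\rho_c+\eps)(2r)^d$ particles. So at least $\eps(n/2r)^d$ blocks are $\eps$-crowded.

For an arbitrary $w$, let $\mathcal R_w$ be the event that $\sigma+Lu_w$ is $\eps$-crowded in at least $\eps(n/2r)^d$ blocks. The odometer $v_w$ is fresh, and it leaves non-negative heights in the blocks. Given $\mathcal F_{v_w}$, the blocks are stabilised independently. By Lemma \ref{paste} and Theorem \ref{box},
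\[\Pro{\mathcal R_w\mid\mathcal F_{v_w}}\leq2^{(n/2r)^d}\exp\left(-\eps(n/2r)^dr^{d-1/2}\right)\leq\exp\left(-cn^d/\sqrt r\right).\]
Since $f_w$ is $\mathcal F_{v_w}$-measurable, Lemma \ref{count} gives
\[\Pro{m(o)=h}\leq\sum_{f\in\mathcal D}\ \sum_{w:\,w(o)=h}\Pro{f_w=f,\ \mathcal R_w}\leq\exp\left(Cn^d\,\frac{\log r}r-\frac{cn^d}{\sqrt r}\right).\]
Fix $r$ so large that the right side is $e^{-c_1n^d}$ with $c_1>0$. Summing over $o$ and over $h\leq e^{c_1n^d/3}$ proves the first claim.

For the second claim we stabilise in rounds. In each round we first run IDLA towards $1$. We then look in turn at the current variables $\chi$ of the occupied sites. If we find a zero, we topple that site and start a new round. Each current variable is either unread or known to equal $1$. So each round is the last with conditional probability at least $p^{n^d}$, and $\Ex{W(\sigma)}\leq(n^dt_{hit}+1)p^{-n^d}$.
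\end{proof}

Together with Markov's inequality, this proves Theorem \ref{main}(i).

\subsection{The Fast Phase}

\begin{thm}\label{fast}
Let $0<\rho'<\rho_c$ and let $\sigma$ be Poisson$(\rho')$ on $\T_n$. Then $W(\sigma)\leq Cn^d$ w.h.p., for some $C=C(d,\lambda,\rho')$.
\end{thm}

If $\rho<\rho'$, then w.h.p.\ this configuration has more than $\rho n^d$ particles. So Theorem \ref{main}(ii) follows by monotonicity.

\begin{proof}
Choose $\rho\in(\rho',\rho_c)$ and put $\eta=(\rho-\rho')/C_0$. We first show that a $(\rho,\eta)$-template exists.

Let $\xi$ be Poisson$(\rho)$ on $Q_r$, and let $r\to\infty$. By Lemma \ref{conc}(iii) and \eqref{green}, w.h.p.\ $\xi$ is $(\rho,\eta)$-dense and $m_{Q_r}^\xi$ is within $2r^{7/4}$ of $G(\rho-\tau_{Q_r}^\xi)$. The latter function changes by at most $Cr$ across an edge. Take a $c\eta r$-net of $Q_r$ whose size is bounded in $r$. Since $\rho<\rho_c$, w.h.p.\ we have $m_{Q_r}^\xi\leq r$ at each point of the net. If $c$ is small enough, it follows that $\max m_{Q_r}^\xi\leq\eta r^2$ w.h.p. So for some $r$, some value of $\xi$ is a template.

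Now apply Proposition \ref{nested}, and let $\ell$ be the largest index with $r_\ell\leq n/3$. The torus is covered by a bounded number of balls of radius $r_\ell/2$, and w.h.p.\ there is an $\ell$-cup at each of their centres. On this event Lemma \ref{confine} gives $m\leq\eps_\ell r_\ell^2$. So \eqref{rim} holds for $k=\ell$ at every $z$. Descending through the scales until a cup is missing, we obtain
\[m(z)\leq r_0^2+\sum_{k\leq\ell}r_{k+1}^2\mathbf 1\{\text{there is no $k$-cup at }z\}.\]
The number of sites without a $k$-cup has mean at most $q_kn^d$. By finite range dependence, its variance is at most $q_kn^d(4r_k+1)^d$. The numbers $q_k$ decay faster than any exponential. So the sum over $z$ of the right side has mean $O(n^d)$ and standard deviation $O(n^{d/2})$. Chebyshev's inequality finishes the proof.
\end{proof}

\subsection{Forgetting the Initial Configuration}

\begin{thm}\label{forget}
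Let $\rho>\rho_c$, and let $\sigma,\sigma'\geq0$ satisfy $\rho n^d\leq|\sigma|=|\sigma'|\leq n^d$. For large $n$ there is a coupling under which $\Pro{\tau^\sigma\neq\tau^{\sigma'}}\leq e^{-cn^d}$.
\end{thm}
\begin{proof}
Starting from $\sigma$, run IDLA towards $\sigma'$. This gives a fresh odometer $w$ with $\sigma+Lw=\sigma'$. Paste a stabilisation of $\sigma'$, with odometer $m'$. By Lemma \ref{paste}, $\sigma+L(w+m')$ has the law of $\tau^{\sigma'}$. Also $w+m'$ is a barrier for $\sigma$, so $m^\sigma\leq w+m'$.

The pasted topplings are legal. So if $w\leq m^\sigma$, then Lemma \ref{least} also gives $w+m'\leq m^\sigma$, and the two final configurations coincide. By Theorem \ref{slow} and Markov's inequality, $w\leq m^\sigma$ fails with probability at most $(1+n^dt_{hit})e^{-cn^d}$. Decreasing $c$ gives the result.
\end{proof}

\subsection{Adding Particles One at a Time}

\begin{cor}\label{avalanche}
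The avalanche sizes $U_k$ satisfy the conclusions of Theorem \ref{main3}.
\end{cor}
\begin{proof}
The order of legal topplings is immaterial. So $W_k=U_0+\dots+U_{k-1}$ is the total number of jumps for $k$ uniformly placed active particles. If $\rho<\rho_c$, then by Theorem \ref{main}(ii), w.h.p.\ $U_k\leq Cn^d$ for all $k\leq\rho n^d$. If $\rho_c<\rho<1$, then by Theorem \ref{main}(i), w.h.p.\ $U_k\geq n^{-d}e^{cn^d}$ for some $k\leq\rho n^d$. Also $\Ex{U_k}\leq\Ex{W_{k+1}}\leq e^{Cn^d}$ in this case. It remains to bound $\Ex{U_k}$ from below.

Start with $k+1$ particles and mark one of them. Topple the unmarked particles as though the marked one were absent. Look at a variable $\chi$ only when its site holds exactly one unmarked particle, and topple at once if it is $0$. Whenever an unmarked particle jumps to the site of the marked one, use the next instruction there to move the marked particle.

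All of these topplings are legal. A move of the marked particle discards the current variable $\chi$ at its site. That variable is either unread, or irrelevant because the site holds at least two unmarked particles. So the unmarked particles evolve as an ARW with $k$ particles. Let $Y$ be the number of moves of the marked particle before they are all asleep. Then $\Ex{W_{k+1}}\geq\Ex{W_k}+\Ex Y$.

During each wait of the marked particle, each unmarked particle makes at most $t_{hit}+1$ jumps in conditional expectation. Hence $\Ex{W_k}\leq k(t_{hit}+1)(\Ex Y+1)$. By Theorem \ref{slow}, $\Ex{U_k}\geq\Ex Y\geq e^{cn^d}$ for $k=\lfloor\rho n^d\rfloor$ with $\rho_c<\rho<1$.
\end{proof}

\section{Conclusions}\label{conclusion}

\subsection{Summary of Our Results}

For every $d\geq2$ and every sleep rate, the number of jumps made by ARW on the torus is linear in the volume below $\rho_c$ and exponential in the volume above it. Together with \cite{HJJ}, this shows that the transition from fast to slow stabilisation occurs at $\rho_c$ in all dimensions. Cutting and pasting enters at both ends of the argument. It turns the qualitative definition of $\rho_c$ into a finite-size criterion, and it turns slow stabilisation into loss of memory.

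\subsection{Further Directions}

Our proof gives no useful value for the constant in the exponent, and it says nothing at $\rho=\rho_c$.

\begin{pbl}
For $\lfloor\rho n^d\rfloor$ particles with $\rho_c<\rho<1$, does $n^{-d}\log W$ converge in probability? If so, how does the limit behave as $\rho\downarrow\rho_c$?
\end{pbl}

\begin{pbl}
Determine the order of $W$ for $\lfloor\rho_cn^d\rfloor$ uniformly placed particles.
\end{pbl}

We have also not proved the subcritical half of Conjecture 25 in \cite{LS}.

\begin{pbl}
Is the mixing time of the wake chain $\Omega(n^2)$ for every $\rho\in(0,\rho_c)$?
\end{pbl}

\appendix
\section{Proofs of the Random Walk Estimates}\label{app}

\begin{proof}[Proof of Lemma \ref{heat}]
The kernel $p_t$ of the continuous-time walk on $\Z^d$ is a product of one-dimensional kernels. Each of these is unimodal and bounded by $Ct^{-1/2}$. Hence $\sum_y|p_t(y+e)-p_t(y)|\leq Ct^{-1/2}$ for a unit vector $e$. On $\ov Q_n$, the function $P_tf$ is the convolution of $p_t$ with the extension of $f$ by odd reflection in the faces. This gives the bound for $P_t$ in (i), and integrating gives the bound for $G_t$.

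The function $d(n^2-x_1^2)$ is non-negative on $\ov Q_n$ and has Laplacian $-1$. So $G1\leq dn^2$. The remaining bound in (i) follows from $G=G_{n^2}+P_{n^2}G$.

For (ii), Jensen's inequality gives $(P_tf(x))^2\leq\sum_yp_t(x-y)f(y)^2$. By unimodality, for each $y$,
\[\sum_{z\in2r\Z^d}\ \max_{x\in z+\ov Q_r}p_t(x-y)\leq C(t^{-1/2}+r^{-1})^d\leq Ct^{-d/2}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{conc}]
\emph{Item (i).} Toppling $y$ adds $f(I)-\Ex{f(I)}$ to $M_f$, where $I$ is a uniform neighbour of $y$ independent of the past. By Hoeffding's lemma, $\exp(\theta M_f(u)-\frac{\theta^2}2\sum D_fu)$ is a supermartingale. Apply the maximal inequality with $\theta=\pm s/v$.

\emph{Item (ii).} For $z\in Q_n$ we have $E_u(z)=M_g(u)$, where $g=G\mathbf 1_{\{z\}}$. Counting visits to the hyperplane $\{x_1=z_1\}$ gives $g\leq Cn$. So $\sum D_g\leq4d\,g(z)\leq Cn$. Apply (i) with $s=n^{7/4}$ and $v=Cn^3$, and sum over $z$.

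\emph{Item (iii).} With the same $g$, we have $\sum g^2\leq Cn\sum g\leq Cn^3$. If $|\theta|g\leq1$, then
\[\log\Ex{e^{\theta G(\sigma-\rho)(z)}}=\rho\sum(e^{\theta g}-1-\theta g)\leq C\theta^2n^3.\]
Take $\theta=\pm cn^{-5/4}$, apply Markov's inequality, and sum over $z$.

\emph{Item (iv).} Walking every particle out of $Q_n$ in turn gives a barrier. So $\sum Dm$ is stochastically dominated by $\sum_{x\in Q_n}Y_x$, where the $Y_x$ are independent and $Y_x$ is the sum of $D$ along a walk from $x$ until it leaves $Q_n$.

Let $\theta=1/(2dAn^2)$ and $F=1+2\theta GD$, so that $1\leq F\leq2$. On $Q_n$ we have $F+\Delta F=F-2\theta D\leq e^{-\theta D}F$. Optional stopping gives $\Ex{e^{\theta Y_x}}\leq F(x)$. Finally,
\[\prod_xF(x)\leq\exp\left(2\theta\sum GD\right)\leq\exp\left(2\theta dn^2\sum D\right),\]
and Markov's inequality gives the claim.
\end{proof}

\end{document}
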